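# A short proof that canonization is fixed-parameter tractable on graphs with an excluded minor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lokshtanov, Pilipczuk, Pilipczuk and Saurabh proved that $H$-minor-free graphs can be canonically labeled in time $f(H)\,n^{O(1)}$. We give a short proof that uses neither the Graph Minor Structure Theorem nor unbreakable decompositions. The algorithm deletes a smallest Weisfeiler–Leman class and recurses on the components. The proof also shows that $f$ is computable.

## 1. Introduction

A *canonical labeling* algorithm numbers the vertices of each input graph so that isomorphic inputs receive the same adjacency matrix.

**Theorem 1.** *There are a computable function $f$ and an algorithm that, given a graph $H$ and an $n$-vertex $H$-minor-free graph $G$, outputs a canonical labeling of $G$ in time $f(H)\,n^{O(1)}$.*

**Previous work.** Ponomarenko [15] tested isomorphism of $H$-minor-free graphs in time $n^{\mathrm{poly}(|H|)}$. Grohe, Neuen and Wiebking [5] improved this to $n^{\mathrm{polylog}|H|}$. Fixed-parameter algorithms were found for treewidth [9], for genus [7, 14], and for $K_{3,h}$-minor-free graphs [14].

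Theorem 1, without the computability of $f$, is due to Lokshtanov, Pilipczuk, Pilipczuk and Saurabh. Their proof, the only one I know of, occupies two long papers. The first [10] reduces the problem to unbreakable graphs by two rounds of recursive understanding. The second [11] starts from the Graph Minor Structure Theorem and compares all optimal near-embeddings of an unbreakable graph. Neuen [14] asked for a simpler algorithm.

**What is new.** We give a much shorter proof, which uses nothing from [9, 10, 11]. It needs no embeddings, tree decompositions, minor testing or replacement gadgets. It also makes $f$ computable, which was left open in [10]. It gives no explicit bound on $f$.

The one deep result we use is Trofimov's classical theorem on infinite vertex-transitive graphs of polynomial growth. That theorem concerns neither minors nor algorithms. It rests on Gromov's polynomial growth theorem; see [8, 21] for short proofs of the two.

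**The idea.** We do not try to cut the graph along small separators. We delete a set $C$ that may be very large, but that has a small *sweep*: an isomorphism-invariant family of subsets containing all prefixes of some ordering of $C$. Sweeps suffice for dynamic programming over cosets (Section 5).

We take $C$ to be a smallest Weisfeiler–Leman class. As the other classes are added one at a time, the vertices of $C$ become connected in a bounded number of merging steps, and each step is described by a graph of quadratic growth (Section 4). Graphs of quadratic growth that look locally the same everywhere have small sweeps (Section 3).

**Borrowed ideas.** Contracting along invariant colourings comes from [15, 5], and the tree-packing argument in Lemma 4 is adapted from [5]. Averaging over geodesics is standard for transitive graphs [4]. Infinite limits of symmetric minor-free graphs appear in [2, 6]. Section 5 adapts the coset techniques of Babai and Luks [3], Luks [12], and Schweitzer and Wiebking [16].

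## 2. Tools and the main proposition

An $H$-minor-free graph is $K_h$-minor-free for $h=\max(4,|V(H)|)$. Put $\delta=2^h$.

A construction is *invariant* if every isomorphism between two inputs carries one output to the other. All our algorithms are invariant, because at each choice they either try every option or choose by an invariant numerical code.

Besides Menger's theorem and basic permutation group algorithms, we use four facts.

**(F1)** (Mader [13].) A $K_h$-minor-free graph with $N$ vertices has at most $\delta N$ edges.

**(F2)** (Alon, Seymour, Thomas [1].) Such a graph has a set of at most $h^{3/2}\sqrt N$ vertices whose deletion leaves components with at most $2N/3$ vertices each.

**(F3)** (Trofimov [19]; see [18, Theorem 2.1].) Let $\Xi$ be a connected, locally finite, vertex-transitive graph whose balls grow at most polynomially in the radius. Then $V(\Xi)$ has an $\mathrm{Aut}(\Xi)$-invariant partition into finite blocks such that the automorphisms fixing any one block induce only finitely many permutations of the set of blocks.

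**(F4)** (Weisfeiler, Leman [20].) For a vertex-coloured graph one can compute, in polynomial time, an invariant colouring of the ordered pairs of vertices by integers, with the following properties. The colours of the pairs $(v,v)$ partition the vertices into *classes*, which refine the given colouring. Call a real matrix *definable* if its $(u,v)$ entry depends only on the colour of $(u,v)$. Then the adjacency matrix and the diagonal indicator matrix of each class are definable. Definable matrices are closed under products, transposes and entrywise operations.

It follows that the diagonal entries, row sums and column sums of a definable matrix are constant on each class. In particular, the edges between two classes form a biregular graph.

An *ordering* of a set $C$ is a bijection $\lambda:\{1,\dots,|C|\}\to C$. Its *prefixes* are the sets $\{\lambda(1),\dots,\lambda(i)\}$ for $0\le i\le |C|$. A *sweep* of $C$ is a family of subsets of $C$ that contains all prefixes of at least one ordering.

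**Proposition 2.** *Given $h$ and a connected $K_h$-minor-free graph $Y$ with $n$ vertices, one can invariantly compute a nonempty set $C\subseteq V(Y)$ and a sweep of $C$ in time $g(h)\,n^{O(1)}$, where $g$ is computable.*

## 3. Sweeps in graphs of quadratic growth

Let $B(x,r)$ be the subgraph induced by the vertices within distance $r$ of $x$. Isomorphisms of balls must map centre to centre. A graph has *growth $K$* if $|B(x,r)|\le K(r+1)^2$ for all $x$ and $r$.

**Lemma 3.** *There are computable functions $r=r(K)$ and $c=c(K)$ with the following property. Given $K$ and a connected $m$-vertex graph $X$ of growth $K$ whose balls of radius $r$ are all isomorphic, one can invariantly compute a sweep of $V(X)$ of size at most $cm^2$, in time $c\,m^{O(1)}$.*

*Proof.* **A local form of (F3).** A *certificate* for a ball $B(o,r)$ consists of integers $0\le\rho<a\le r/2$ and a set $\sigma(o)$ with $o\in\sigma(o)\subseteq B(o,\rho)$, subject to two conditions. The first is:

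(i) Every automorphism of $B(o,a)$ preserves $\sigma(o)$, and $B(x,a)\cong B(o,a)$ for all $x\in B(o,\rho+1)$.

For any vertex $x$ with $B(x,a)\cong B(o,a)$, let $\sigma(x)$ be the image of $\sigma(o)$ under an isomorphism $B(o,a)\to B(x,a)$. By (i), the choice of isomorphism does not matter. The second condition is:

(ii) If an isomorphism $\psi:B(o,a)\to B(o',a)$ satisfies $\psi(x)\in\sigma(x)$ for all $x\in B(o,\rho)$, then it does so for all $x\in B(o,\rho+1)$.

In (ii) we have $o'\in\sigma(o)$, so all the balls involved lie inside $B(o,2a)$. Hence having a certificate is a decidable property of $B(o,r)$.

*Claim. There is an $r$ with the following property. In any graph, if $|B(o,i)|\le K(i+1)^2$ for all $i\le 2r$, and $B(x,r)\cong B(o,r)$ for all $x\in B(o,r)$, then $B(o,r)$ has a certificate.*

Suppose there is a counterexample for every $r$. By König's lemma there is a connected, locally finite graph $\Xi$ with a vertex $o$ such that each ball $B(o,i)$ of $\Xi$ is the central $i$-ball of infinitely many counterexamples. In $\Xi$ we have $B(x,i)\cong B(o,i)$ for all $x$ and $i$. So $\Xi$ has growth $K$ and, by König's lemma again, is vertex-transitive.

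Let $\sigma(x)$ be the block of $x$ given by (F3). If $\Xi$ is finite, use singleton blocks. Choose $\rho$ so that $B(o,\rho)$ contains $\sigma(o)$, and so that each of the finitely many nontrivial block permutations induced by the stabilizer of $\sigma(o)$ moves some block meeting $B(o,\rho)$. Then an automorphism that fixes every block meeting $B(o,\rho)$ fixes all blocks.

If (i) failed for infinitely many $a$, a subsequence of the offending maps would converge pointwise to an automorphism that fixes $o$ but not its block. So (i) holds for large $a$, and then the two meanings of $\sigma(x)$ agree. If (ii) failed for infinitely many $a$, the limit would be an automorphism that fixes every block meeting $B(o,\rho)$ but moves some block. So both conditions hold for some $a$. This certificate lies in $B(o,2a)$, which occurs in a counterexample with $r\ge 2a$. This contradiction proves the claim.

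For each $r$, the property in the claim concerns only finitely many possible balls $B(o,2r)$. So the least such $r$ can be computed from $K$. Call it $r(K)$, and put $t=K(r+1)^2$.

**The algorithm.** Do the following for every vertex $v$ of $X$ and every ordering of $B(v,r)$. Colour the vertices of $B(v,r)$ by their positions, and all other vertices by $0$. Repeatedly recolour each vertex $x$ by the isomorphism type of the coloured ball $B(x,r)$, until the partition into colours stops changing. In each round, find the types by brute force and number them in lexicographic order.

We show that each final colour occurs at most $t$ times. Fix a certificate for one $r$-ball of $X$. Since all $r$-balls are isomorphic, $\sigma(x)$ is defined for every $x$, and (ii) holds with any vertex in place of $o$. Call $x$ *pinned* if all vertices of its colour lie in $\sigma(x)$. The vertices of $B(v,\rho)$ are pinned, because their colours are unique.

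Suppose all of $B(u,\rho)$ is pinned. Let $w\in B(u,\rho+1)$, and let $w'$ have the colour of $w$. There is a colour-preserving isomorphism $B(w,r)\to B(w',r)$. Since $\rho+1+a\le r$, it restricts to an isomorphism $\psi:B(u,a)\to B(\psi(u),a)$. We have $\psi(x)\in\sigma(x)$ on $B(u,\rho)$, so (ii) gives $w'=\psi(w)\in\sigma(w)$. Thus all of $B(u,\rho+1)$ is pinned, including $B(u',\rho)$ for each neighbour $u'$ of $u$. By connectivity every vertex is pinned, and $|\sigma(x)|\le t$.

For each of the at most $m\cdot t!$ colourings, output every set that consists of all vertices of the first few colours and some vertices of the next colour. These sets form an invariant sweep of size at most $t!\,2^t m^2$. ∎

## 4. Proof of Proposition 2

### 4.1 A tower of partitions

Let $Y^*$ be $Y$ with every edge subdivided once. It is still $K_h$-minor-free. Colour it so that original and subdivision vertices have different colours, and apply (F4). Every class is then an independent set.

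Let $C$ be a smallest class of original vertices, breaking ties by colour, and put $s=|C|$. **Every class has at least $s/2$ vertices.** Indeed, a class of subdivision vertices is adjacent to every vertex of some original class, and its members have degree two.

List the classes as $W_0=C,W_1,\dots,W_\ell$, always taking next the class of least colour that is adjacent to an earlier class. Call the first such earlier class its *parent*. This makes the classes into a tree rooted at $C$. By biregularity, every vertex outside $C$ has a neighbour in the parent of its class.

Let $Y_i=Y^*[W_0\cup\dots\cup W_i]$. Every component of $Y_i$ meets $C$, and these intersections form a partition $\mathcal P_i$ of $C$ into *parts*. The partition $\mathcal P_0$ consists of singletons, and $\mathcal P_\ell=\{C\}$.

The relation "in the same component of $Y_i$" is the support of a power of a definable matrix, so it is definable. Taking row sums shows that **the parts of $\mathcal P_i$ have equal size**.

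For $i\ge1$, let $L_i$ be the $0/1$ matrix of the relation "$u\in C$, and $w\in W_i$ has a neighbour in the component of $Y_{i-1}$ containing $u$". It too is definable. Taking column sums shows that all vertices of $W_i$ are adjacent to the same number $e_i\ge1$ of components of $Y_{i-1}$.

If $e_i=1$, then $\mathcal P_i=\mathcal P_{i-1}$. If $e_i\ge2$, we call $i$ a *merge*. In that case $|\mathcal P_i|\le|\mathcal P_{i-1}|/2$.

For a merge $i$, let $X_i$ be the graph on $\mathcal P_{i-1}$ in which two parts are adjacent if their components in $Y_{i-1}$ have a common neighbour in $W_i$. The components of $X_i$ correspond to the parts of $\mathcal P_i$.

### 4.2 There are few merges

**Lemma 4.** *There are fewer than $2p$ merges, where $p=4\delta+1$.*

*Proof.* Suppose not. Let $j$ be the $p$-th merge, and put $b=|\mathcal P_j|$. Then $b\le s/2^p\le s/(4p)$.

Mark the classes $W_i$ of $p$ later merges. Let $T$ be the union of the paths from $C$ to the marked classes in the tree of classes. A *lift* of a subtree of $T$ is a choice of one vertex from each of its classes, such that the vertices chosen in a class and in its parent are adjacent.

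**Step 1: many disjoint lifts.** Take a largest family of disjoint lifts of $T$ whose vertices in $C$ lie in distinct parts of $\mathcal P_j$. Let $k$ be its size. We show that $k\ge b/2$. Suppose $k<b/2$.

Cut $T$ at its branching nodes into downward paths, called *segments*. There are fewer than $2p$ segments. Consider a segment from $W$ down to $W'$, and let $I\subseteq W$ and $J\subseteq W'$ be the vertices used by our $k$ lifts. Call $x\in W$ and $y\in W'$ *compatible* if the segment has $k+1$ disjoint lifts with top ends $I\cup\{x\}$ and bottom ends $J\cup\{y\}$.

Define *good* vertices in the end classes of segments, from the leaves upward. A vertex $x\in W$ is good if, for every segment going down from $W$, it is compatible with some good vertex at the bottom. In particular, all vertices of a leaf class are good. Let $\beta(W)$ be the fraction of $W$ that is not good.

For a segment from $W$ to $W'$, let $U'$ be the set of good vertices of $W'$. Let $U\subseteq W$ be the set of vertices compatible with no vertex of $U'$; note that $I\subseteq U$. Direct the edges between consecutive classes of the segment downward.

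This digraph does not contain $k+1$ disjoint paths from $U$ to $U'\cup J$. Otherwise we could augment the $k$ existing paths. Augmentation keeps all old ends in use, so it would produce a compatible pair in $U\times U'$. By Menger's theorem, some set of at most $k$ vertices therefore meets all paths from $U$ to $U'$.

Start a random downward walk at a uniformly random vertex of $W$. By biregularity it is uniform on every class of the segment. So it meets that set with probability at most $2k/s$, and hence
$$|U|/|W|\le\beta(W')+2k/s .$$
Summing over the segments gives $\beta(C)\le 2p\cdot 2k/s<2pb/s\le 1/2$.

The parts already used cover less than half of $C$. So some unused part contains a good vertex. Starting from it, choose compatible good vertices down every segment. The resulting paths fit together into $k+1$ disjoint lifts of $T$ that start in distinct parts. This contradicts maximality.

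**Step 2: a dense minor.** Let every vertex outside $C$ point to a neighbour in the parent class, following the $k$ lifts where they apply. The pointers lead each vertex $v$ to a *root* in $C$. If $v\in Y_i$, then $v$ and its root lie in the same component of $Y_i$.

For $P\in\mathcal P_j$, let the *cell* of $P$ be the set of vertices with root in $P$. It contains the component of $Y_j$ that contains $P$, so it is connected. Contracting the cells gives a minor with $b$ vertices.

Suppose a lift starts in $P$. For each marked class $W_i$, the cell of $P$ contains a vertex $w\in W_i$. Since $e_i\ge2$, this vertex has a neighbour in a component of $Y_{i-1}$ that does not contain $P$. That neighbour lies in the cell of some $P'$ such that $P$ and $P'$ are in the same part of $\mathcal P_i$, but not of $\mathcal P_{i-1}$. Different values of $i$ give different parts $P'$.

So at least $b/2$ vertices of the minor have degree at least $p$. The minor has at least $pb/4>\delta b$ edges, contrary to (F1). ∎

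### 4.3 Each merge has quadratic growth

**Lemma 5.** *Every $X_i$ has growth $K=8\kappa^2$, where $\kappa=18\delta(\delta+1)h^2$.*

*Proof.* Write $X=X_i$ and $b=|V(X)|$.

**Step 1: for every $q\ge1$, there is a set $S$ of at most $\kappa b/\sqrt q$ vertices such that all components of $X-S$ have at most $q$ vertices.**

In an $N$-vertex $K_h$-minor-free graph, $6h^2N/\sqrt q$ deletions suffice for this. Indeed, apply (F2) repeatedly to components of size $x>q$, charging $h^2/\sqrt x$ to each of their vertices. The total charge of a vertex is at most $h^2q^{-1/2}\sum_{j\ge0}(2/3)^{j/2}<6h^2q^{-1/2}$.

Contracting the components of $Y_{i-1}$ in $Y_i$ gives a bipartite minor $F$ with sides $V(X)$ and $W_i$. We have $b\le s\le2|W_i|$. So (F1) gives $e_i|W_i|\le3\delta|W_i|$, that is, $e_i\le3\delta$.

Take a minimal set $W\subseteq W_i$ that contains a common neighbour of the two ends of each edge of $X$. Each $w\in W$ is the only such common neighbour for some edge. Contracting each $w$ into an end of its edge gives a minor with $b$ vertices and at least $|W|$ edges. Hence $|W|\le\delta b$.

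Now apply the deletion bound above to $F[V(X)\cup W]$, which has at most $(\delta+1)b$ vertices. Replace each deleted vertex of $W$ by its at most $3\delta$ neighbours. This gives $S$.

**Step 2: averaging over geodesics.** Call a matrix indexed by $V(X)$ definable if it becomes definable when each index is replaced by all vertices of its part, with zeros outside $C\times C$. The parts have equal size, so these matrices are closed under products as well as entrywise operations. They have constant diagonals and constant row sums. They include the identity and the adjacency matrix of $X$, which is read off from $L_iL_i^{\mathsf T}$.

Let $N_t(u,v)$ be the number of shortest $u$–$v$ paths if $\mathrm{dist}(u,v)=t$, and $0$ otherwise. Let $N'_t$ be obtained from $N_t$ by inverting its nonzero entries. Both matrices are definable. In particular, for a fixed radius $r$, all $r$-balls have the same size $\gamma$.

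For each of the $b\gamma$ ordered pairs at distance at most $r$, send one unit of flow, split evenly among the shortest paths. The flow through a vertex $z$ is the $(z,z)$ entry of
$$\sum_{t+t'\le r}N_t\,N'_{t+t'}\,N_{t'},$$
so it does not depend on $z$. Each path has at most $r+1$ vertices, so this common value is at most $(r+1)\gamma$.

At most $bq$ of the pairs lie within one component of $X-S$. Every other pair sends all its flow through $S$. Therefore
$$b\gamma\le bq+\frac{\kappa b}{\sqrt q}\,(r+1)\gamma .$$
Taking $q=4\kappa^2(r+1)^2$ gives $\gamma\le2q=K(r+1)^2$. ∎

### 4.4 Building the sweep

Let $r=r(K)$ and $c=c(K)$ be as in Lemma 3. Compute the tower. Find the isomorphism types of all $r$-balls in all the graphs $X_i$ by brute force, which Lemma 5 allows.

Suppose some $X_i$ has two non-isomorphic $r$-balls, and take the first such $i$. Colour $Y^*$ by its current classes, and split $C$ further by the type of the ball around each vertex's part. Then repeat Section 4.1 with this colouring. The number of classes increases each time, so this happens at most $|V(Y^*)|$ times.

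In the end, Lemma 3 applies to every component of every $X_i$. We build a sweep of every part in the tower, starting with $\{\emptyset,\{v\}\}$ for each singleton.

Let $i$ be a merge, and let $P\in\mathcal P_i$ be the union of $P_1,\dots,P_m\in\mathcal P_{i-1}$. Lemma 3 gives a sweep $\mathcal S$ of $\{P_1,\dots,P_m\}$. Take all sets $(\bigcup S)\cup S'$, where $S\in\mathcal S$ and $S'$ belongs to the sweep of some $P_j$. They form a sweep of $P$, since we can list $P_1,\dots,P_m$ in an order allowed by $\mathcal S$ and list each $P_j$ in an order allowed by its own sweep.

This multiplies the largest sweep size by at most $cm^3$. The values of $m$ at the successive merges have product $s$. By Lemma 4, the final sweep of $C$ has size at most $2c^{2p}s^3$. It is computed invariantly in time $g(h)\,n^{O(1)}$, with $g$ computable. This proves Proposition 2. ∎

## 5. From sweeps to canonical labelings

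A *coset on $V$* is a set $\lambda\Theta=\{\lambda\circ\theta:\theta\in\Theta\}$ of orderings of $V$, where $\Theta$ is a permutation group on the positions. It is stored as $\lambda$ together with polynomially many generators. Invariance refers to the set of orderings, not to its representation. The *width* of a coset is the number of distinct prefixes of its members.

The following operations take polynomial time [17]:

- selecting the members that have a given element in a given position, which yields a coset or the empty set;
- concatenating cosets on disjoint sets;
- restricting to a set that occupies the same positions in all members;
- forming the *span* of cosets $\lambda_i\Theta_i$, that is, the smallest coset containing them, which is $\lambda_1\langle\Theta_i,\ \lambda_1^{-1}\lambda_i : i\rangle$.

The same operations apply to cosets of pairs of orderings.

**Lemma 6.** *Let $\Lambda$ be a coset on $A$ of width $w$, and let $R\subseteq A\times A$. Let $\Pi$ be a coset of pairs $(\lambda,\mu)$ of orderings, each of which begins with a member of $\Lambda$. To each pair assign the $|A|\times|A|$ matrix that records whether $(\lambda(i),\mu(j))\in R$. The pairs whose matrix is lexicographically least form a coset. It can be computed in time polynomial in $w$ and the input size.*

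*Proof.* Read the matrices row by row, so that each pair lists the elements of $A\times A$ in some order. Let $\Pi_k$ be the set of pairs that minimize the first $k$ entries. Divide $\Pi_k$ into pieces according to the set $Q$ of the first $k$ elements listed.

Each piece is a coset. Its group consists of the elements of the group of $\Pi$ that preserve the set of the first $k$ matrix positions and the entries there. Each $Q$ has the form $(S\times A)\cup(\{x\}\times S')$, where $S$ and $S'$ are prefixes of members of $\Lambda$. So there are $O(w^2|A|)$ pieces.

To pass from $k$ to $k+1$, split every piece by the next element listed. Keep the resulting cosets whose next entry is least, and take the span of those with the same new set $Q$. At $k=|A|^2$ a single piece remains. ∎

The same splitting and spanning, applied to $\Lambda$ itself, lists all its prefixes. Applying Lemma 6 to $\Pi=\{(\lambda,\lambda):\lambda\in\Lambda\}$ gives a subcoset $\Lambda|R$ of $\Lambda$, all of whose members give $R$ the same matrix.

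Let $G$ be a graph. A coset on $V\subseteq V(G)$ is *consistent* if all its members give $G[V]$ the same adjacency matrix. Fix a consistent coset $\Lambda$ on $A\subseteq V(G)$, of width $w$. If $Z$ is a union of components of $G-A$, an *extension to $Z$* is a consistent coset on $A\cup Z$ whose members all begin with a member of $\Lambda$. We use two operations.

**Pooling.** Given several consistent cosets on the same set, keep those whose adjacency matrix is least, and take their span. The orderings with a given matrix form a coset, so the result is consistent. Likewise, pooling extensions gives an extension.

**Gluing.** Let $\Lambda_0$ and $\Lambda_1$ be extensions to disjoint sets $Z_0$ and $Z_1$. Apply Lemma 6 to $\Lambda_0\times\Lambda_1$, with $R$ the equality relation. For each surviving pair $(\lambda,\mu)$, take $\lambda$ followed by the vertices of $Z_1$ in the order given by $\mu$. These orderings form a coset. In all surviving pairs, the two orderings of $A$ differ by the same permutation of positions. There are no edges between $Z_0$ and $Z_1$. So the result is consistent, and is an extension to $Z_0\cup Z_1$.

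**Lemma 7.** *Suppose that each $N\subseteq A$ with $|N|\ge h$ is the neighbourhood of fewer than $h$ components of $G-A$. Given an extension $\Lambda_Z$ to each component $Z$, one can invariantly compute an extension to $V(G)\setminus A$ in time $h!\,(w|V(G)|)^{O(1)}$.*

*Proof.* **Components with the same neighbourhood $N$.** If $|N|\ge h$, glue their extensions in every possible order and pool the results.

If $|N|<h$, do the following for every ordering $\nu$ of $N$, and pool the results. For a coset $M$, let $M[\nu]$ be the subcoset that minimizes the position of $\nu(1)$, then that of $\nu(2)$, and so on. List $N$ by $\nu$, and list $Z$ as in a member of $\Lambda_Z[\nu]$. The resulting adjacency matrix of $G[N\cup Z]$ does not depend on the member. Call it the *code* of $Z$.

Consider all orderings that consist of a member of $\Lambda[\nu]$ followed by the components in some order of nondecreasing code, with each $Z$ listed as in a member of $\Lambda_Z[\nu]$. They all have the same adjacency matrix, so their span is an extension. To compute the span, concatenate the cosets for one such order of the components. Then add generators that exchange the position intervals of consecutive components with equal codes.

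**Different neighbourhoods.** For a prefix $S$ of a member of $\Lambda$ and a set $D\subseteq S$, let $Z(S,D)$ be the union of the components whose neighbourhood meets $S$ exactly in $D$. At most $w|V(G)|$ pairs $(S,D)$ give a nonempty set. We compute extensions to these sets in order of decreasing $|S|$, using $\Lambda$ as the extension to the empty set.

The case $S=A$ was treated above. Otherwise, for every $x\notin S$ such that $S\cup\{x\}$ is a prefix, we have
$$Z(S,D)=Z(S\cup\{x\},D)\ \sqcup\ Z(S\cup\{x\},D\cup\{x\}).$$
Glue the extensions to these two sets, and pool over all such $x$. The extension to $Z(\emptyset,\emptyset)$ is the answer. ∎

**Lemma 8.** *Given a sweep $\mathcal S$ of $C$, one can invariantly compute, in polynomial time, a coset on $C$ of width at most $|\mathcal S|$.*

*Proof.* Discard the members of $\mathcal S$ that cannot be reached from $\emptyset$ by adding one element at a time within $\mathcal S$. For each remaining $S$, in order of increasing size, we compute a coset $\Lambda_S$ on $S$ whose prefixes all lie in $\mathcal S$. The case $S=\emptyset$ is trivial.

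Let $\mathcal S_S=\{D\in\mathcal S:D\subseteq S\}$, and let $I_S$ be the incidence graph between $S$ and $\mathcal S_S$. For each $x\in S$ with $S\setminus\{x\}\in\mathcal S$, append $x$ to $\Lambda_{S\setminus\{x\}}$. This gives a coset $M$ on $S$ with all prefixes in $\mathcal S_S$.

The components of $I_S-S$ are the single vertices $D\in\mathcal S_S$, and their neighbourhoods are distinct. Appending the vertex $D$ to $M|(D\times D)$ gives an extension of $M$ to that component. So Lemma 7, with $h=2$, gives a consistent coset on $V(I_S)$. Pool these cosets over $x$, and let $\Lambda_S$ be the restriction of the result to $S$.

By consistency, any two members of $\Lambda_S$ differ by a permutation of $S$ that preserves $\mathcal S_S$. Some member has all its prefixes in $\mathcal S_S$, so all members do. Output $\Lambda_C$. ∎

**Proof of Theorem 1.** The procedure $\mathrm{Extend}(A,\Lambda,Z)$ takes a consistent coset $\Lambda$ on $A$ and a union $Z$ of components of $G-A$. It returns an extension to $Z$.

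1. If $Z$ is empty, return $\Lambda$.
2. If $G[Z]$ is disconnected, call Extend on each component, and combine the results by Lemma 7 in $G[A\cup Z]$. The hypothesis of the lemma holds, since otherwise $G$ would have a $K_{h,h}$ minor, and hence a $K_h$ minor.
3. If $G[Z]$ is connected, apply Proposition 2 to $G[Z]$ and then apply Lemma 8. This gives a nonempty set $C\subseteq Z$ and a coset on $C$. Let $\Lambda'$ be $\Lambda$ concatenated with this coset, and let $E$ be the adjacency relation of $G[A\cup C]$. Return $\mathrm{Extend}(A\cup C,\ \Lambda'|E,\ Z\setminus C)$.

Run the procedure with $A=\emptyset$ and $Z=V(G)$. The sets $C$ chosen in different calls are disjoint, so there are at most $2n+1$ calls. Concatenation at most adds widths, and passing to a subcoset does not increase the width. So every coset $\Lambda$ or $\Lambda'$ has width at most $g(h)\,n^{O(1)}$. The total time is therefore $f(H)\,n^{O(1)}$, with $f$ computable.

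The result is an invariant consistent coset on $V(G)$. Its adjacency matrix is thus the same for isomorphic inputs, and any member gives a canonical labeling. ∎

The proof also covers vertex-coloured graphs. Write the colours on the diagonal of the adjacency matrix. In step 3, also apply the operation $|(D\times D)$ for each colour class $D$ of $A\cup C$, in order of colour.
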